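\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\ep{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\one{\mathbf 1}

\title{The Critical Stochastic Heat Flow on Riemannian Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent On a closed surface, the parabolic Anderson model with the intrinsic noise of regularity $\alpha$ is well posed for $\alpha>0$. The endpoint $\alpha=0$ is space-time white noise, which is scaling critical. We show that as $\alpha\downarrow0$ the solution has a random limit in a window around the coupling $\beta^2=\pi j_0^2\alpha$, where $j_0$ is the first zero of the Bessel function $J_0$. The limit is deterministic below the window and zero above it. More generally, we construct the critical stochastic heat flow on every surface of bounded geometry, and prove that it depends on the approximating noise only through a scattering length. For long-range noises this is new even in the plane. Finally, we compute the contribution of curvature to the second moment Lyapunov exponent, and show that on the universal cover of a closed surface the flow has a phase transition exactly when the Euler characteristic is negative.
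\end{abstract}

\tableofcontents

\section{Introduction}

Let $M$ be a closed Riemannian surface of area $m_0$ and Gauss curvature $K$, and let $\Delta=\operatorname{div}\operatorname{grad}$. The parabolic Anderson model started from a finite measure $\mu$ is
\begin{equation}\label{pam}
\partial_tu=\tfrac12\Delta u+\beta u\,\dot W_{\alpha,\rho},\qquad u(0,\cdot)=\mu,
\end{equation}
understood in the mild It\^o--Walsh sense \cite{Wal,Dal}. The noise is the one introduced by Chen and Ouyang \cite{CO}. It is Gaussian and white in time. Its spatial covariance $G_{\alpha,\rho}$ is the kernel of the operator which acts as $(-\Delta)^{-\alpha}$ on functions of mean zero and multiplies constants by $\rho\ge0$. Dalang's condition reads $\alpha>0$. Under this condition \eqref{pam} was solved in \cite{CO} for $K\le0$, and by Chen, Neel and Ouyang \cite{CNO} without restriction on the curvature. Both papers also treat higher dimensions.

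The reason given in \cite{CO} for coloring the noise is that curvature first appears in dimension two, where white noise is already too rough for the It\^o theory. With space-time white noise the equation is invariant under diffusive scaling, so the theories of subcritical singular SPDEs do not apply either. In the plane, a substitute for the solution is the \emph{critical $2d$ stochastic heat flow}. Following the moment computations in \cite{BC,GQT}, Caravenna, Sun and Zygouras \cite{CSZ} obtained it as a limit of directed polymers, and Tsai \cite{Tsai} as a limit of the mollified equation. Its domain of attraction was enlarged in \cite{Sur} and in \cite{DHP}, the latter covering a broad class of translation invariant models with finite range of dependence. Point interactions, which describe its moments, have been considered on surfaces in the physics literature \cite{ET}. We know of no construction of the random flow on a curved surface.

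This paper gives such a construction, and determines what happens to \eqref{pam} at the end of its range of well-posedness. We say that $\mu$ has \emph{finite energy} if $\iint\log_+(1/d(x,y))\,\mu(dx)\mu(dy)<\infty$.

\begin{theorem}\label{thm:intro}
Let $M$ be any closed surface, let $\rho\ge0$, and let $j_0=2.4048\ldots$ be the first zero of $J_0$. Write the coupling as
\[
\beta^2=\pi j_0^2\,\alpha\,e^{\alpha\theta_\alpha},
\]
and regard the solution of \eqref{pam} at time $t>0$ as a measure $u_t$. The following holds as $\alpha\downarrow0$.
\begin{enumerate}
\item[(1)] If $\theta_\alpha\to-\infty$ and $\mu$ has finite energy, then $u_t$ converges in probability to the solution of the heat equation.
\item[(2)] If $\theta_\alpha\to\theta\in\R$, the fundamental solution of \eqref{pam} converges in law to a continuous, non-deterministic flow $(Z^\theta_{s,t})$ of random measures on $M\times M$, whose law depends only on $M$ and $\theta$. If $\mu$ has finite energy, the finite-dimensional distributions of $u$ converge, and the mean of the limit solves the heat equation started from $\mu$. If $\mu$ is a Dirac mass, then $u_t\to0$ in probability.
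\item[(3)] If $\theta_\alpha\to+\infty$, then $u_t\to0$ in probability for every $\mu$.
\end{enumerate}
\end{theorem}

This is a special case of our main result, Theorem \ref{thm:main}. That theorem holds on every complete surface of bounded geometry. It applies to any family of noises whose covariance is, up to a uniformly small error, a nonnegative function of the distance that concentrates on the diagonal. In particular, mollified white noise has the same limit $Z^\theta$, and on $\R^2$ we recover the flow of \cite{CSZ,Tsai}.

The covariance in Theorem \ref{thm:intro} behaves like $\alpha^2d(x,y)^{2\alpha-2}$, so it is spread over a diverging number of scales. Planar models with correlations of this kind were studied away from the critical point by Cosco, Cottini and Donadini \cite{CCD} and by Berger and Cottini \cite{BeC}, who also found thresholds given by Bessel zeros. The critical case is left open in \cite{BeC}, where convergence to the stochastic heat flow in a suitable window is predicted. Example \ref{ex:long} proves the continuum form of this prediction.

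Our second result describes how $Z^\theta$ responds to the geometry, which is the question that motivated \cite{CO}. We say that $Z^\theta$ \emph{dies out} if $Z^\theta_{0,t}(B\times M)\to0$ in probability as $t\to\infty$ for every ball $B$.

\begin{theorem}\label{thm:geo}
(1) Let $M$ be closed, and let $\Lambda_M$ be the largest eigenvalue of $\frac14\Delta+\frac13K$. Then
\[
\lim_{t\to\infty}\frac1t\log\E\big[Z^\theta_{0,t}(M\times M)^2\big]=e^\theta+\Lambda_M+o(1)\qquad\text{as }\theta\to\infty .
\]
If $\chi_M$ is the Euler characteristic, then $\Lambda_M\ge2\pi\chi_M/(3m_0)$, with equality exactly when $K$ is constant.

(2) Let $M$ have bounded geometry. There is $\theta_c(M)\in[-\infty,\infty)$ such that $Z^\theta$ dies out for $\theta>\theta_c$ and does not for $\theta<\theta_c$. If the volume of balls grows at most quadratically, then $\theta_c=-\infty$. If the heat kernel satisfies $\sup_x\int_1^\infty P_t(x,x)\,dt<\infty$, then $\theta_c>-\infty$.
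\end{theorem}

A normal cover of a closed surface is transient unless its deck group is virtually $\Z^k$ with $k\le2$ \cite{VSC}. For such covers, exactly one of the two conditions in (2) therefore holds. In particular, the universal cover of a closed surface $M$ has a phase transition if and only if $\chi_M<0$. In the plane, extinction at strong coupling is due to \cite{CT,BCT}. For the role of the large-scale geometry in non-critical models, see \cite{CSeZ,BCO}.

Let us explain the method. The known constructions rest on bounds for higher moments, obtained by expanding over collision patterns \cite{GQT,CSZ}. Recent sharp results for many planar particles are in \cite{LW,FS}. We use no expansion. The $n$-th moment solves a Schr\"odinger equation on $M^n$, and we show that, after a cutoff at large distances,
\[
\prod_{i<j}\psi\big(d(x_i,x_j)\big)\prod_{i,j,k\text{ distinct}}\big(d(x_i,x_j)+d(x_i,x_k)\big)^{-\kappa}
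\]
is a supersolution. Here $\psi$ is the two-particle solution of zero energy and $\kappa$ is small. The first product cancels the potential but creates three-particle errors, and the second product absorbs them. The computation is pointwise, so curvature and long-range correlations cause no difficulty. Products of this type are borrowed from the theory of many-particle Hardy inequalities \cite{HHLT,Lun}. To identify the limit we use a Lindeberg replacement in time, an idea taken from \cite{Tsai}. For extinction we adapt the fractional moment arguments of \cite{CSY,CV}.

We do not treat the lattice model of \cite{BeC}, the behavior at $\theta_c$, or, in cases (1) and (2) of Theorem \ref{thm:intro}, general measures of infinite energy.

Section 2 introduces the scattering length and states the main theorem. Section 3 proves the moment upper bounds, and Section 4 proves convergence. Section 5 contains the variance lower bounds and the extinction results. Theorem \ref{thm:geo} is proved in Section 6.

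\bigskip
The following conventions are in force from now on.
\begin{itemize}
\item $M$ is a connected complete surface of \emph{bounded geometry}: the injectivity radius is positive, and $K$ and each of its covariant derivatives are bounded. The Laplacian of $M^n$ is also denoted by $\Delta$.
\item We write $r=d(x,y)$. We fix $r_0\le1$, small compared with the injectivity radius, so that $|\Delta_xr-1/r|\le Cr$ for $0<r\le r_0$.
\item $P_t=e^{t\Delta/2}$. We use the standard bounds \cite{LY,Gri,Cha}
\begin{equation}\label{hk}
P_t(x,y)\le\frac C{t\wedge1}e^{-r^2/(Ct)},\qquad P_1(x,y)\ge c_R\ \ (r\le R),\qquad|P_t(x,y)-p_t(r)|\le C\ \ (t\le2),
\end{equation}
where $p_t(r)=(2\pi t)^{-1}e^{-r^2/(2t)}$.
\item $\chi$ is a smooth nonincreasing function with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. Euler's constant is $\gamma_E$, and $\|X\|_p=(\E|X|^p)^{1/p}$.
\item Kernels are composed as operators, and $\la\mu,Zg\ra=\iint\mu(dx)Z(x,y)g(y)\,dy$. A function $f$ is identified with the measure $f\,dx$.
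\end{itemize}

\section{Colored Noise and Its Scattering Length}

Let $v\ge0$ be continuous on $(0,\infty)$, with $v(r)=O(r^{c-2})$ at $0$ for some $c\in(0,2)$. Let $\psi$ solve
\begin{equation}\label{ode}
\psi''+\psi'/r+v\psi=0,\qquad\psi(0+)=1,\quad\lim_{r\to0}r\psi'(r)=0.
\end{equation}
The \emph{scattering length} $a(v)\in(0,\infty]$ is the first zero of $\psi$. Up to this zero, $\psi$ is a nonincreasing concave function of $\log r$. If $v\not\equiv0$, then $a(\lambda v)$ is finite, continuous and decreasing in $\lambda>0$ by Sturm comparison, and it tends to $\infty$ as $\lambda\downarrow0$.

\begin{definition}
A family $(V_\ep)$ of symmetric positive semidefinite kernels on $M$, continuous off the diagonal, is \emph{admissible} if
\[
V_\ep(x,y)=v_\ep(d(x,y))+e_\ep(x,y),
\]
where each $v_\ep$ is as above and, as $\ep\to0$, $\sup|e_\ep|\to0$ and $\sup_{r\ge b}v_\ep(r)\to0$ for every $b>0$. We put $a_\ep=a(v_\ep)$.
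\end{definition}

Let $W$ be white in time with spatial covariance $V_\ep$, which now includes the coupling constant. Let $Z^\ep_{s,t}(x,y)$ be the fundamental solution of $\partial_tu=\frac12\Delta u+u\dot W$, so that $u(t,\cdot)=\mu Z^\ep_{0,t}$. We view it as a Radon measure on $M^2$, with the vague topology, and $Z^\ep_{s,s}$ is the identity.

\begin{theorem}\label{thm:main}
Let $(V_\ep)$ be admissible, with $a_\ep\to a\in[0,\infty]$. Let $\mu$ be a finite measure, $f\in C_c(M)$, $g\in C_b(M)$ and $t>0$.
\begin{enumerate}
\item[(1)] If $a=\infty$ and $\mu$ has finite energy, then $\la\mu,Z^\ep_{0,t}g\ra\to\la\mu,P_tg\ra$ in probability.
\item[(2)] If $a=2e^{-\gamma_E-\theta/2}$ with $\theta\in\R$, then $Z^\ep$ converges in law, locally uniformly in $(s,t)$, to a continuous process $Z^\theta$ whose law depends only on $M$ and $\theta$. Moreover:
\begin{enumerate}
\item[(a)] $Z^\theta$ is independent over disjoint time intervals, $\E Z^\theta_{s,t}=P_{t-s}$, and all moments of $\la f,Z^\ep_{s,t}g\ra$ converge. For $s<t<t'$,
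\[
\la f,Z^\theta_{s,t}P_hZ^\theta_{t+h,t'}g\ra\longrightarrow\la f,Z^\theta_{s,t'}g\ra\quad\text{in probability as }h\downarrow0.
\]
\item[(b)] If $\mu$ has finite energy, then $\la\mu,Z^\ep_{0,t}g\ra$ converges in law, jointly for finitely many $(t,g)$, to the $L^2$ limit $\lim_{h\downarrow0}\la\mu P_h,Z^\theta_{h,t}g\ra$.
\item[(c)] If $f\ge0$ and $f\not\equiv0$, then $\la f,Z^\theta_{0,t}1\ra$ has positive variance.
\item[(d)] For every $x\in M$, $\la\delta_x,Z^\ep_{0,t}1\ra\to0$ in probability.
\end{enumerate}
\item[(3)] If $a=0$, then $\la\mu,Z^\ep_{0,t}1\ra\to0$ in probability.
\end{enumerate}
\end{theorem}

For fixed $\ep$ we need only the usual facts of the It\^o--Walsh theory. We drop $\ep$ from the notation when possible, and set
\[
L_n=\tfrac12\Delta+\sum_{i<j}V(x_i,x_j)\ \text{ on }M^n,\qquad Q^n_t=e^{tL_n},\qquad Q_t=Q^2_t.
\]

\begin{lemma}\label{lem:basic}
The kernel $Z_{s,t}$ is nonnegative, has mean $P_{t-s}$, depends only on the noise in $[s,t]$, and satisfies $Z_{s,t}Z_{t,t'}=Z_{s,t'}$. Reversing time and transposing preserves the law of $Z$. We have $\E\prod_{i\le n}Z_{s,t}(x_i,y_i)=Q^n_{t-s}(\mathbf x,\mathbf y)$. For $\lambda\le1$, the flow with covariance $\lambda V$ can be realized as a conditional expectation of $Z$.
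\end{lemma}

\begin{proof}
Replace $W$ by $P_\tau W$, which has a bounded continuous covariance. All claims then follow from the Feynman--Kac formula over Brownian bridges. For the last one, write $W=\sqrt\lambda\,W'+\sqrt{1-\lambda}\,W''$ with independent copies $W',W''$. The mixed moments of these approximations are Schr\"odinger kernels with pair potentials $V^{\tau,\tau'}=(P_\tau\otimes P_{\tau'})V$. These potentials converge to $V$ locally uniformly off the diagonal. By \eqref{hk} they satisfy the uniform Kato bound $\int_0^tP_s^{\otimes2}|V^{\tau,\tau'}|\,ds\le C_\ep t^{c/2}$ for $t\le1$. By Khasminskii's lemma the kernels are bounded and converge. Hence the approximations converge in every $L^p$, and the claims pass to the limit.
\end{proof}

It follows that replacing a factor $Z_{t,t+h}$ by $P_h$ in a product over disjoint intervals is a conditional expectation. By Jensen's inequality, both this operation and a decrease of the coupling lower $L^p$ norms, and raise the expected square root of the mass.

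\begin{proof}[Proof of Theorem \ref{thm:intro} from Theorem \ref{thm:main}]
Compare the two formulas
\[
G_{\alpha,0}(x,y)=\int_0^\infty\frac{t^{\alpha-1}}{\Gamma(\alpha)}\Big(P_{2t}(x,y)-\frac1{m_0}\Big)dt,\qquad
c_\alpha r^{2\alpha-2}=\int_0^\infty\frac{t^{\alpha-1}}{\Gamma(\alpha)}p_{2t}(r)\,dt,
\]
where $c_\alpha=\Gamma(1-\alpha)/(4^\alpha\pi\Gamma(\alpha))$. Using \eqref{hk} for $t\le1$ and the spectral gap for $t\ge1$, we get $G_{\alpha,\rho}=c_\alpha r^{2\alpha-2}+O(1)$ uniformly in $\alpha\le\frac12$. Thus $\beta^2G_{\alpha,\rho}$ is admissible as soon as $\beta\to0$. This holds in cases (1) and (2), and in case (3) we may assume it by decreasing $\beta$. The solution of \eqref{ode} is $\psi(r)=J_0(\beta\sqrt{c_\alpha}\,r^\alpha/\alpha)$, so
\[
a_\alpha^{-2}=\Big(\frac{\beta^2c_\alpha}{j_0^2\alpha^2}\Big)^{1/\alpha}
=\frac{e^{\theta_\alpha}}4\Big(\frac{\Gamma(1-\alpha)}{\Gamma(1+\alpha)}\Big)^{1/\alpha}
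=\frac14e^{\theta_\alpha+2\gamma_E+o(1)}.\qedhere
\]
\end{proof}

\begin{example}[White noise]
Let $V_\ep=\beta_\ep^2P_\ep$ and $v_\ep=\beta_\ep^2p_\ep$. Then $a_\ep=\sqrt\ep\,a(\beta_\ep^2p_1)$. Any prescribed value $a_\ep=a\in(0,\infty)$ is attained with some $\beta_\ep\to0$, which does not depend on $M$. The family is admissible by \eqref{hk}. So $Z^\theta$ exists on every $M$ for every $\theta$.

On $\R^2$, the approximation in \cite{Tsai} with a radial mollifier is admissible too. Its limit is not deterministic, so by Theorem \ref{thm:main}, applied along a subsequence, it is one of the $Z^\theta$. By diffusive scaling, the two families of flows coincide.
\end{example}

\begin{example}[Critical long-range correlations]\label{ex:long}
On $\R^2$, let $H\ge0$ be a continuous radial covariance function with $H(r)\sim r^{-2}(\log r)^q$ at infinity. Let $V_\ep=\beta_\ep^2\ep^{-2}H(r/\ep)$, and define the critical window by $\ep\,a(\beta_\ep^2H)\to a\in(0,\infty)$. The solution of \eqref{ode} for $\beta_\ep^2H$ has no zero in $[\ep^{-1/2},\ep^{-3/4}]$. Sturm comparison in the variable $\log r$ then gives $\beta_\ep^2=O(|\log\ep|^{-q-2})$. Hence the family is admissible, and its limit is the planar stochastic heat flow.
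\end{example}

We finish with a reduction, which is assumed in the rest of the paper.

\begin{lemma}
In Theorem \ref{thm:main} we may assume that $v_\ep=0$ on $[b_\ep,\infty)$, where $b_\ep\to0$.
\end{lemma}

\begin{proof}
Let $b_\ep\to0$ so slowly that $\sigma_\ep=\sup_{r\ge b_\ep/2}v_\ep\to0$. Put $\tilde v=v\,\chi(\cdot/b_\ep)$ and move $v-\tilde v$ into $e_\ep$. Write $\tilde\psi$ for the new solution of \eqref{ode}, and $a,\tilde a$ for the two scattering lengths. Then $\tilde a\ge a$. If $\tilde a>a$, the Wronskian identity gives
\[
a|\psi'(a)|\,\tilde\psi(a)=\int_0^a(v-\tilde v)\psi\tilde\psi\,r\,dr.
\]
By concavity, $\psi(r)\le a|\psi'(a)|\log(a/r)$ and $\tilde\psi(r)\le\tilde\psi(a)\big(1+\log(a/r)/\log(\tilde a/a)\big)$ for $r<a$. Hence $4\le\sigma_\ep a^2(1+1/\log(\tilde a/a))$. So $\tilde a/a\to1$ when $a$ stays bounded, and in all cases $a$ and $\tilde a$ have the same limit.
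\end{proof}

\section{A Supersolution and Moment Upper Bounds}

In this section $a_\ep\ge a_*>0$, all times lie in $[0,T]$, and $\ep$ is small. Constants may depend on $a_*$, $T$ and the order of the moment, but not on $\ep$. They depend on $M$ only through the bounds on its geometry. In particular, they are unchanged if $M$ is dilated by a factor larger than one.

The diagonals of $M^n$ have codimension two, so Brownian motion does not hit them. It\^o's formula and Fatou's lemma therefore give the following principle, for any positive $\Psi$ which is $C^2$ off the diagonals:
\begin{equation}\label{principle}
L_n\Psi\le C\Psi\text{ off the diagonals}\quad\Longrightarrow\quad Q^n_t\Psi\le e^{Ct}\Psi\text{ off the diagonals}.
\end{equation}

\subsection{Two particles}

On $(0,a_\ep)$ the function $\zeta=-r\psi'/\psi$ is nonnegative and nondecreasing, since $-r\psi'$ increases and $\psi$ decreases. For $r\ge b_\ep$ it equals $1/\log(a_\ep/r)$. For $\ell\le\ell_0:=\min(r_0/2,a_*/3)$, define
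\[
\phi_\ell(r)=\exp\int_{r\wedge\ell}^\ell\chi(s/\ell)\,\zeta(s)\frac{ds}s,\qquad\eta_\ell=\frac1{\log(a_\ep/\ell)}\le1.
\]
Thus $\phi_\ell$ is a multiple of $\psi$ on $(0,\ell/2]$, equals $1$ on $[\ell,\infty)$, and increases with $\ell$. We regard it as a function on $M^2$, and write $\phi=\phi_{\ell_0}$ and $\eta=\eta_{\ell_0}$. Let $L^0=\frac12\Delta+v(r)=L_2-e_\ep$.

\begin{lemma}\label{lem:two}
If $b_\ep<\ell/2$, then
\begin{gather*}
1\le\phi_\ell\le1+\eta_\ell\log_+(\ell/r),\qquad|(\log\phi_\ell)'|\le\frac{\eta_\ell}r\one_{r\le\ell},\\
\frac{\eta_\ell}2\le\int_0^\infty v\phi_\ell\,r\,dr\le2\eta_\ell,\qquad|L^0\phi_\ell|\le C_\ell\,\eta_\ell\one_{r\le\ell}.
\end{gather*}
\end{lemma}

\begin{proof}
For $r\le\ell$ we have $\phi_\ell(r)\le\psi(r)/\psi(\ell)$, and the first bound follows by concavity in $\log r$. The second follows from the monotonicity of $\zeta$. By \eqref{ode}, the integral is the value of $-r\phi_\ell'$ at $\ell/2$. This value is $\zeta(\ell/2)\phi_\ell(\ell/2)\in[\eta_\ell/2,2\eta_\ell]$. Finally,
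\[
L^0\phi_\ell=\phi_\ell''+\phi_\ell'/r+v\phi_\ell+O(r|\phi_\ell'|).
\]
On $(0,\ell/2]$ the first three terms cancel and $r|\phi_\ell'|\le2\eta_\ell$. On $[\ell/2,\ell]$ we have $v=0$, and $\phi_\ell'$ and $\phi_\ell''$ are bounded by $C_\ell\eta_\ell$.
\end{proof}

\subsection{Many particles}

Take a maximal $1$-separated set of points $z\in M$ and a Borel partition of $M$ into \emph{cells} $D_z\subset B(z,1)$. A \emph{weight} is a positive $C^2$ function with $|\nabla\omega|+|\nabla^2\omega|\le m\omega$, where $m$ is a fixed large constant. Sums and positive multiples of weights are weights. Smoothing $e^{-m'd(z,\cdot)}$ with a uniform partition of unity, for $m'$ larger than the exponential rate of volume growth, gives weights $\omega_z$ with
\begin{equation}\label{weights}
\omega_z\asymp e^{-m'd(z,\cdot)},\qquad\int\omega_z\le C,\qquad\sum_z\omega_z\le C.
\end{equation}
A weight varies by a bounded factor on unit balls, so $\sup\omega\le C\|\omega\|_{L^q}$ for $q=1,2$.

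Let $\bar r$ be a smooth, concave, nondecreasing function of $r$, equal to $r$ on $[0,r_0/2]$ and constant on $[r_0,\infty)$. It defines a metric on $M$ which is smooth off the diagonal, and
\begin{equation}\label{rbar}
\bar r\le1,\qquad|\nabla_x\bar r|\le1,\qquad\Delta_x\bar r\ge1/\bar r-C.
\end{equation}
On $M^n$ we write $r_{ij}$ and $\bar r_{ij}$ for the distances between $x_i$ and $x_j$. For even $n$, let $r_*$ be the minimum of $\bar r_{ij}$ over all pairs other than $\{1,2\},\{3,4\},\dots,\{n-1,n\}$, with $r_*=1$ if $n=2$.

\begin{proposition}\label{prop:super}
For every even $n$ and every weight $\omega$,
\[
Q^n_t\omega^{\otimes n}\le C\,\omega^{\otimes n}\,r_*^{-1/2}\prod_{l=1}^{n/2}\phi(r_{2l-1,2l})\le C\,\omega^{\otimes n}\sum_{i<j}\bar r_{ij}^{\,-3/4}.
\]
\end{proposition}

\begin{proof}
Let $\kappa\le1/(4n^3)$ be a positive number, to be chosen in terms of $n$ only. Fix $\ell\le\ell_0$ with $1/\log(a_*/\ell)\le\kappa$, so that $\eta_\ell\le\kappa$. Write $\sum^*$ for a sum over ordered triples $(i,j,k)$ of distinct indices, and set
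\[
H=\sum_{i<j}\log\phi_\ell(r_{ij}),\quad\Theta={\sum}^*\log(\bar r_{ij}+\bar r_{ik}),\quad\Xi=\sum_i\log\omega(x_i),\quad S={\sum}^*\frac1{\bar r_{ij}\bar r_{ik}}.
\]
For $\Psi=e^{H-\kappa\Theta+\Xi}$ we have
\begin{equation}\label{expand}
\frac{L_n\Psi}\Psi=\frac{L_ne^H}{e^H}-\frac\kappa2\Delta\Theta-\kappa\nabla H\cdot\nabla\Theta+\frac12|\nabla\Xi-\kappa\nabla\Theta|^2+\frac12\Delta\Xi+\nabla H\cdot\nabla\Xi.
\end{equation}
Below, $C_n$ depends only on $n$.

\emph{Step 1: The pair factors.} By Lemma \ref{lem:two},
\[
\frac{L_ne^H}{e^H}=\sum_{i<j}\frac{L_2\phi_\ell}{\phi_\ell}(x_i,x_j)+\frac12{\sum}^*\nabla_i\log\phi_\ell(r_{ij})\cdot\nabla_i\log\phi_\ell(r_{ik})\le C+\kappa^2S.
\]

\emph{Step 2: The triple factors.} Let $p=\bar r_{ij}$ and $q=\bar r_{ik}$. By \eqref{rbar}, $\Delta(p+q)\ge2/p+2/q-C$ and $|\nabla(p+q)|^2\le4+1+1=6$. Since $(p+q)^2\ge4pq$,
\[
\Delta\log(p+q)\ge\frac2{pq}-\frac6{(p+q)^2}-\frac C{p+q}\ge\frac1{2pq}-\frac C{\sqrt{pq}}\ge\frac1{4pq}-C.
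\]
Hence $\Delta\Theta\ge S/4-C$. The same gradient bound gives $|\nabla\Theta|^2\le C_nS$.

\emph{Step 3: The cross term.} Each term in the expansion of $\nabla H\cdot\nabla\Theta$ is bounded in absolute value by $2\kappa\,\bar r_{ll'}^{-1}(\bar r_{ij}+\bar r_{ik})^{-1}$, with $l\in\{i,j,k\}$ and $l'\ne l$. Choose $l''\in\{i,j,k\}\setminus\{l,l'\}$. The triangle inequality gives $\bar r_{ll''}\le\bar r_{ij}+\bar r_{ik}$, so the term is at most $2\kappa S$. Thus $|\nabla H\cdot\nabla\Theta|\le C_n\kappa S$.

\emph{Step 4: The weight.} Both $|\nabla\Xi|$ and $|\Delta\Xi|$ are bounded. For $r_{ij}\le\ell$, the quantity $\nabla r_{ij}\cdot\nabla\Xi$ is the difference between the derivatives of $\log\omega$ along the geodesic from $x_i$ to $x_j$ at its two ends. It is therefore $O(r_{ij})$, and $|\nabla H\cdot\nabla\Xi|\le C$.

Inserting these bounds in \eqref{expand} gives $L_n\Psi/\Psi\le C+(C_n\kappa^2-\kappa/8)S\le C$ for small $\kappa$. Since $\Psi\ge c\,\omega^{\otimes n}$, \eqref{principle} yields $Q^n_t\omega^{\otimes n}\le C\Psi$.

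In each triple, at least one of $\bar r_{ij},\bar r_{ik}$ enters the minimum $r_*$, so $e^{-\kappa\Theta}\le r_*^{-1/4}$. The factors $\phi_\ell\le\phi$ grow at most logarithmically, so those whose pair enters $r_*$ have product at most $Cr_*^{-1/4}$. This proves the first inequality. The second follows from the same logarithmic bound.
\end{proof}

\subsection{The effect of a short time interval}

It matters that the first bound in Proposition \ref{prop:super} carries exactly one factor $\phi$ on each selected pair, because $v\phi$ has bounded integral. This lets us control the quadratic variation.

\begin{lemma}\label{lem:incr}
Let $\omega$ be an integrable weight, $|f|\le\omega$ and $p\ge2$.

(1) We have $\|\la\omega,Z_{s,t}1\ra\|_p\le C\|\omega\|_{L^1}$. For $g$ in $L^1$ or $L^\infty$,
\[
\big\|\la f,Z_{s,t}(Z_{t,t+h}-P_h)g\ra\big\|_p^2\le C\big(\eta\|\omega\|_{L^2}^2+\sup|e_\ep|\,\|\omega\|_{L^1}^2\big)\int_0^h\|P_\tau g\|_{L^\infty}^2\,d\tau.
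\]

(2) Let $|g|\le\omega$ and $h\le1$. Let $Z'$ be either $Z$ or an independent flow satisfying the assumptions of this section. Then
\[
\big\|\la f,Z_{s,t}(Z_{t,t+h}-P_h)Z'_{t+h,t'}g\ra\big\|_p\le C_\omega h^{2/5}.
\]
\end{lemma}

\begin{proof}
We may take $p\ge20$ even. For $q=1,2$ we have
\begin{equation}\label{local}
\sup_y\int\omega(x)^q\,\bar r(x,y)^{-3/4}dx\le C\int\omega^q.
\end{equation}
Integrating Proposition \ref{prop:super} gives the first claim of (1). By the mild equation, the variable in the second claim equals
\[
\int_t^{t+h}\!\!\int_M(fZ_{s,\tau})(x)\,P_{t+h-\tau}g(x)\,W(d\tau,dx).
\]
Put $u_\tau=\omega Z_{s,\tau}$. The density of the quadratic variation is at most
\[
\|P_{t+h-\tau}g\|^2_{L^\infty}\big(q_\tau+\sup|e_\ep|\,\la u_\tau,1\ra^2\big),\qquad q_\tau=\iint v(r)u_\tau(x)u_\tau(y)\,dx\,dy.
\]
By Lemma \ref{lem:two}, both marginals of the measure $\nu=v\phi\,\omega^{\otimes2}dx\,dy$ have density at most $C\eta\omega^2$. Each pair entering $r_*$ joins two different factors of $\nu^{\otimes p/2}$. So Proposition \ref{prop:super} and \eqref{local} give
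\[
\E q_\tau^{p/2}\le C\int r_*^{-1/2}\,d\nu^{\otimes p/2}\le C\big(\eta\|\omega\|_{L^2}^2\big)^{p/2}.
\]
The Burkholder and Minkowski inequalities prove (1).

For (2), let $\tau\le1$ and let $X_1,\dots,X_p$ be independent with density $P_\tau(x,\cdot)$. By \eqref{hk}, $\E\,\omega(X_1)^2\le C\omega(x)^2$ and $\E\,\bar r(X_1,X_2)^{-3/2}\le C/\tau$. Proposition \ref{prop:super} and the Cauchy--Schwarz inequality give
\begin{equation}\label{smooth}
\E\big[(P_\tau Z'_{t+h,t'}\omega)(x)^p\big]\le C\tau^{-1}\omega(x)^p.
\end{equation}
The operator $P_{\tau/2}$ maps $L^p$ to $L^\infty$ with norm at most $C\tau^{-1/p}$. It follows that
\[
\big\|\,\|P_\tau Z'_{t+h,t'}g\|_{L^\infty}\big\|_p\le C_\omega\tau^{-2/p}\le C_\omega\tau^{-1/10}.
\]
Now apply (1) conditionally on $Z'_{t+h,t'}g$, and use Minkowski's inequality again.
\end{proof}

\section{Convergence and Rough Initial Conditions}

Unless stated otherwise, $a_\ep\to a\in(0,\infty)$ in this section. We will often use the bound
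\begin{equation}\label{first}
\E|\la f,Z_{s,t}g\ra|\le\la|f|,P_{t-s}|g|\ra,
\end{equation}
which extends convergence statements from $f,g\in C_c^\infty$ to $f\in L^1$ and $g\in C_b$.

\subsection{The second moment}

Write $\phi^\ep$ for $\phi$, and let $U^\ep=L_2\phi^\ep/\phi^\ep$. By Lemma \ref{lem:two}, $U^\ep$ is uniformly bounded. Off the diagonal, $\phi^\ep\to\phi^0$ and $U^\ep\to U^0=\Delta\phi^0/(2\phi^0)$, where $\phi^0$ is defined with $\zeta=1/\log(a/r)$. Near the diagonal $\phi^0$ is a multiple of $\log(a/r)$, and $1\le\phi^\ep\le C\phi^0$ everywhere. Following the ground state description of point interactions in \cite{AHS}, put
\[
\mathcal D=\{F\in H^1(M^2):\phi^0F,\ \phi^0\nabla F\in L^2\},\qquad
\mathcal E(\phi^0F)=\int\big(\tfrac12|\nabla F|^2-U^0|F|^2\big)(\phi^0)^2.
\]
This is a closed form on $L^2(M^2)$, bounded below, with domain $\phi^0\mathcal D$. Let $-L^\theta$ be its self-adjoint operator.

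\begin{proposition}\label{prop:two}
We have $\|Q_t\|_{L^2\to L^2}\le e^{Ct}$, and $Q_t\to e^{tL^\theta}$ strongly as $\ep\to0$.
\end{proposition}

\begin{proof}
We first note that $C_c^\infty(M^2)$ is dense in $\mathcal D$. By cutoffs it suffices to work in a chart where $(\phi^0)^2\asymp(1+\log_+|x-y|^{-1})^2$. The average of this function over a small ball is at most a constant times its value at the center. Hence mollification is uniformly bounded, and so strongly convergent, in the weighted $L^2$ space.

Integration by parts gives, for $F$ smooth and compactly supported off the diagonal,
\begin{equation}\label{gs}
\int\tfrac12|\nabla(\phi^\ep F)|^2-V|\phi^\ep F|^2=\int\big(\tfrac12|\nabla F|^2-U^\ep|F|^2\big)(\phi^\ep)^2.
\end{equation}
Such $F$ are dense in $H^1$. For fixed $\ep$, the function $\phi^\ep$ is bounded, and $V$ and $|\nabla\phi^\ep|^2$ are in the Kato class. So multiplication by $\phi^\ep$ is an automorphism of $H^1$, and \eqref{gs} holds on $H^1$. In particular $L_2\le C$.

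Let $\lambda$ be non-real with large real part, let $G\in C_c(M^2)$, and write $(\lambda-L_2)^{-1}G=\phi^\ep F_\ep$. By \eqref{gs}, $\phi^\ep F_\ep$ and $\phi^\ep\nabla F_\ep$ are bounded in $L^2$, and
\[
\int\big(\tfrac12\nabla F_\ep\cdot\nabla\xi+(\lambda-U^\ep)F_\ep\xi\big)(\phi^\ep)^2=\int G\xi\phi^\ep,\qquad\xi\in C_c^\infty(M^2).
\]
As $\phi^\ep\ge1$, the family $F_\ep$ is bounded in $H^1$. The functions $\phi^\ep$, $(\phi^\ep)^2$ and $U^\ep(\phi^\ep)^2$ converge in $L^2_{\rm loc}$. Thus every weak limit point $F$ lies in $\mathcal D$ and satisfies the limiting identity. By density, $\phi^0F=(\lambda-L^\theta)^{-1}G$. So the resolvents converge weakly. At a non-real point this implies strong convergence, by the resolvent identity. The uniform bound $L_2\le C$ then gives convergence of the semigroups.
\end{proof}

\subsection{Proof of convergence and of Theorem \ref{thm:main}(2a)}

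\emph{Step 1: Tightness.} For $f,g\in C_c^\infty$,
\[
\la f,(Z_{s,t+h}-Z_{s,t})g\ra=\la f,Z_{s,t}(Z_{t,t+h}-P_h)g\ra+\la f,Z_{s,t}(P_hg-g)\ra.
\]
By Lemma \ref{lem:incr}(1), this is $O(\sqrt h)$ in every $L^p$. Time reversal gives the same bound for increments in $s$. Kolmogorov's criterion, applied to a countable dense family of pairs $(f,g)$, gives tightness.

\medskip
\emph{Step 2: Inserting gaps.} Let $Z=Z^\ep$ and $Z'=Z'^{\,\ep'}$ be independent flows from two admissible families with the same limit $a$. Fix finitely many $f_j,g_j\in C_c^\infty$, bounded in absolute value by an integrable weight $\omega$, and dyadic times $s_j<t_j\le T$. Let $Y=(\la f_j,Z_{s_j,t_j}g_j\ra)_j$, and define $Y'$ in the same way. It suffices to prove that, for $F\in C_b^3$,
\begin{equation}\label{goal}
\E F(Y)-\E F(Y')\to0\qquad\text{as }\ep,\ep'\to0.
\end{equation}
For a small $\delta=2^{-N}$ and $h<\delta/2$, put
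\[
X_k=P_h\,Z_{k\delta+h,(k+1)\delta-h}\,P_h,
\]
and define $X_k'$ from $Z'$. Let $\tilde Y$ be obtained from $Y$ by replacing each $Z_{k\delta,(k+1)\delta}$ with $X_k$, and similarly for $\tilde Y'$. Insert the $O(1/\delta)$ gaps one at a time. Each change is a conditional expectation of a variable covered by Lemma \ref{lem:incr}(2). Therefore
\[
\|Y-\tilde Y\|_2+\|Y'-\tilde Y'\|_2\le C\delta^{-1}h^{2/5}.
\]

\emph{Step 3: Replacing one block.} Use $X_l$ for the blocks $l<k$, $X'_l$ for the blocks $l>k$, and $P_\delta$ for block $k$. Call the resulting vector $Y^k$. If $[s_j,t_j]$ contains block $k$, write $Y^k_j=\la\hat f_j,P_\delta\hat g_j\ra$, where $\hat f_j$ collects the earlier blocks and $\hat g_j$ the later ones, and set
\[
\xi_j=\la\hat f_j,(X_k-P_\delta)\hat g_j\ra,\qquad\xi_j'=\la\hat f_j,(X'_k-P_\delta)\hat g_j\ra.
\]
Otherwise set $\xi_j=\xi_j'=0$. Then $\E F(\tilde Y)-\E F(\tilde Y')$ is the sum over $k$ of $\E F(Y^k+\xi)-\E F(Y^k+\xi')$. Expand both terms around $Y^k$, which is independent of $X_k$ and $X_k'$.

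The first order terms have mean zero.

By Jensen's inequality and Lemma \ref{lem:incr}(2), $\|\xi_j\|_3\le C\delta^{2/5}$. The same holds for $\xi_j'$ by time reversal. So the third order remainders are $O(\delta^{6/5})$, uniformly in $h$.

For the second order terms, let
\[
\mathcal K(x,x',y,y')=\E[X_k(x,y)X_k(x',y')]=\big(P_h^{\otimes2}Q_{\delta-2h}P_h^{\otimes2}\big)\big((x,x'),(y,y')\big),
\]
and define $\mathcal K'$ from $X_k'$. By Proposition \ref{prop:two}, these kernels are bounded by $C_h$ and have the same pointwise limit. The $\hat f_j$ are independent of the $\hat g_j$. By \eqref{smooth}, time reversal and Jensen's inequality, $\|\hat f_j(x)\|_2+\|\hat g_j(x)\|_2\le C_h\omega(x)$. Hence the second order terms differ by at most
\[
C_h\int_{M^4}|\mathcal K-\mathcal K'|\,\omega^{\otimes4},
\]
which tends to zero by dominated convergence.

Altogether, $\limsup|\E F(Y)-\E F(Y')|\le C\delta^{-1}h^{2/5}+C\delta^{1/5}$. Letting $h\to0$ and then $\delta\to0$ proves \eqref{goal}.

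\medskip
\emph{Step 4: Properties of the limit.} Independence passes to the limit. So do all moments, by Lemma \ref{lem:incr}(1). The variable $\la f,Z_{s,t}P_hZ_{t+h,t'}g\ra$ becomes a continuous function of $Z$ once all its integration variables are cut off to a compact set. The cutoff error is uniformly small in $L^1$ by the first moment formula. Thus, for $g\in C_c$, Lemma \ref{lem:incr}(2) passes to the limit and gives the flow property. It extends to $g\in C_b$ by first moments. \qed

\subsection{Proof of Theorem \ref{thm:main}(1) and (2b)}

Let $a\in(0,\infty]$, and let $\mu$ have finite energy. Proposition \ref{prop:super} gives $|Q_sg^{\otimes2}|\le C\phi$. By orthogonality and Duhamel's formula,
\begin{align*}
\big\|\la\mu,Z_{0,t}g\ra-\la\mu P_h,Z_{h,t}g\ra\big\|_2^2
&=\la\mu^{\otimes2},(Q_h-P_h^{\otimes2})Q_{t-h}g^{\otimes2}\ra\\
&\le C\la\mu^{\otimes2},N_h\ra,\qquad N_h:=\int_0^hP_s^{\otimes2}\big((v+1)\phi\big)\,ds.
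\end{align*}
Lemma \ref{lem:two} gives $\frac12\Delta\phi\le C-v\phi$. By It\^o's formula,
\[
P_h^{\otimes2}\phi+\int_0^hP_s^{\otimes2}(v\phi)\,ds\le\phi+Ch,
\]
so $N_h\le C(1+\log_+(1/r))$.

Now suppose that $d(x,x')\ge b>2b_\ep$. For $(y,y')$ in the support of $v$, one of $d(x,y)$ and $d(x',y')$ is at least $b/4$, and the corresponding heat kernel is at most $C_b$. Since $v\phi$ has bounded marginals, we get $N_h(x,x')\le C_bh$. Splitting the integral at $r=b$ and using the finite energy, we conclude that
\begin{equation}\label{rough}
\lim_{h\downarrow0}\limsup_{\ep\to0}\big\|\la\mu,Z^\ep_{0,t}g\ra-\la\mu P_h,Z^\ep_{h,t}g\ra\big\|_2=0.
\end{equation}
If $a<\infty$, the variables $\la\mu P_h,Z^\ep_{h,t}g\ra$ converge jointly in law, by Section 4.2 and \eqref{first}. By \eqref{rough} and Fatou's lemma, their limits are Cauchy in $L^2$ as $h\downarrow0$, and (2b) follows. If $a=\infty$, then $\eta\to0$. Lemma \ref{lem:incr}(1) and \eqref{first} give $\la\mu P_h,Z^\ep_{h,t}g\ra\to\la\mu,P_tg\ra$ in $L^1$, and (1) follows from \eqref{rough}. \qed

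\section{Lower Bounds and Extinction}

Let $w_t=e^{tL^0}1$. It is nondecreasing in $t$. By Lemma \ref{lem:two}, the principle \eqref{principle} for $L^0$, and the Feynman--Kac formula,
\begin{equation}\label{w}
1\le w_t\le e^{C\eta t}\phi,\qquad|\log(Q_t1/w_t)|\le t\sup|e_\ep|.
\end{equation}
We look for lower bounds of the form
\begin{equation}\label{A}
\int_{B(z,R)^2}(w_T-1)\ge A\qquad\text{for all }z\in M\text{ and all small }\ep.
\end{equation}
We will use diffusive scaling. Multiplying lengths by $\lambda$, times by $\lambda^2$ and $V$ by $\lambda^{-2}$ preserves the equation, and multiplies the scattering length by $\lambda$.

\subsection{Lower bound for the variance}

\begin{lemma}\label{lem:lower}
(1) If $a_\ep\ge a_*$, then for all $R,T>0$ the bound \eqref{A} holds with $A=c_{R,T}\,\eta$.

(2) There are $R,c,T_0,\lambda_0$ with the following property. If $M$ is dilated by a factor at least $\lambda_0$, and $a_\ep=1$ on the dilated surface, then \eqref{A} holds there with $A=e^{cT}$ for every $T\ge T_0$.
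\end{lemma}

\begin{proof}
(1) We may assume $R\le r_0$. Let $B=B(z,R)$, $\xi=\chi(d(z,\cdot)/R)$ and $\Phi=\phi\,\xi^{\otimes2}$. As in Step 4 of Proposition \ref{prop:super}, $\nabla r\cdot\nabla\xi^{\otimes2}=O(r)$. So $|L^0\Phi|\le C\phi\one_{B^2}$ off the diagonal. Since $\Phi\in H^1$ and functions supported off the diagonal form a core for the form, $\Phi$ is in the domain of $L^0$. Also $\int L^0\Phi=\int v\Phi\ge c\eta$, by Lemma \ref{lem:two}. From $\frac d{ds}\int\Phi w_s=\int(L^0\Phi)w_s$ we obtain
\[
cT\eta\le\int\Phi(w_T-1)-\int_0^T\!\!\int(L^0\Phi)(w_s-1)\,ds\le C\int_{B^2}\phi\,(w_T-1).
\]
By \eqref{w}, $w_T-1\le C\eta(1+\log_+(1/r))$, so $\int_{B^2}\phi^2(w_T-1)\le C\eta$. The Cauchy--Schwarz inequality gives the claim.

(2) Let $\varphi$ be the multiple of $\psi$ on $(0,1/e]$ which equals $\log(1/r)$ on $[b_\ep,1/e]$. Continue it by $\frac12\log_+(e/r)$ for $r\ge1/e$. Integration by parts gives
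\[
2\pi\int_0^\infty(\varphi'^2-v\varphi^2)\,r\,dr=2\pi\big(-1+\tfrac12\big)=-\pi.
\]
Moreover $|\varphi'|\le1/r$, $\varphi\le1+\log_+(1/r)$ and $\int v\varphi\,r\,dr=1$. Let $F(x,y)=\xi(x)\varphi(r)$, now with $\xi=(1-d(z,\cdot)/R_1)_+$. Then
\[
\tfrac12|\nabla F|^2-vF^2=\xi^2(\varphi'^2-v\varphi^2)+\xi\varphi\varphi'\,\nabla\xi\cdot\nabla_xr+\tfrac12\varphi^2|\nabla\xi|^2.
\]
Integrate in $y$ in polar coordinates about $x$. The area element is $r(1+O(\lambda_0^{-2}r^2))$, and the middle term has zero angular mean. Therefore
\[
\int\tfrac12|\nabla F|^2-vF^2\le(-\pi+C\lambda_0^{-2})\int\xi^2+C\int|\nabla\xi|^2.
\]
Choose $R_1$ and then $\lambda_0$ large. The right side is then at most $-2c\|F\|_{L^2}^2$ for some $c>0$, and $\|F\|_{L^2}\asymp1$. The spectral theorem and Jensen's inequality give $\la F,e^{TL^0}F\ra\ge e^{2cT}\|F\|^2_{L^2}$.

Let $R=R_1+e$. We have $\|(F-N)_+\|_{L^2}\le Ce^{-N}$, and $\|e^{TL^0}\|\le e^{C_1T}$ by \eqref{gs}. Taking $N=C_1T$,
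\[
N^2\int_{B(z,R)^2}w_T\ge\la F\wedge N,e^{TL^0}(F\wedge N)\ra\ge e^{2cT}\|F\|^2_{L^2}-C.
\]
This proves (2) for large $T$.
\end{proof}

The variance of $\la f,Z_{0,t}1\ra$ is $\la f^{\otimes2},Q_t1-1\ra$. Hence Lemma \ref{lem:lower}(1), \eqref{w} and the convergence of moments prove Theorem \ref{thm:main}(2c).

\subsection{Decay of a fractional moment}

\begin{lemma}\label{lem:step}
Assume $a_*\le a_\ep\to a<\infty$ and \eqref{A}. Let $D$ be a union of $n$ cells. Let $\nu$ be a random finite measure, independent of $Z_{0,T}$, with $\E\nu(D^c)\le\sigma$. For small $\ep$, uniformly in $\nu$ and in the choice of the cells,
\[
\E\la\nu P_1,Z_{0,T}1\ra^{1/2}\le(1-q)\,\E\,\nu(M)^{1/2}+q\sqrt{2\sigma},\qquad
q=\min\Big\{\frac{c_RA}n,\ \frac{c_{R,T}A^2}{\eta^2},\ \frac12\Big\}.
\]
The constant $c_R$ does not depend on $T$.
\end{lemma}

\begin{proof}
First let $\nu$ be a deterministic probability measure with $\nu(D)\ge\frac12$. Then $I:=\sum_z\nu(D_z)^2\ge1/(4n)$. Put $f=\nu P_1$ and $X=\la f,Z_{0,T}1\ra-1$.

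By \eqref{hk}, $f\le C\omega$ for the weight $\omega=\sum_z\nu(D_z)\omega_z$. By \eqref{weights} and Cauchy--Schwarz, $\|\omega\|_{L^1}\le C$ and $\|\omega\|_{L^2}^2\le CI$. So Lemma \ref{lem:incr}(1) gives $\|X\|_4^2\le C_T\eta I+o(1)$.

On the other hand, $f\ge c_R\nu(D_z)$ on $B(z,R)$, and these balls have bounded overlap. So \eqref{w} and \eqref{A} give $\E X^2\ge c_RAI-o(1)$. Both $o(1)$ terms can be absorbed, because $I\ge1/(4n)$.

With $y^2=2\E X^4/\E X^2$ we have $\E[X^2;|X|\le y]\ge\frac12\E X^2$, and hence
\[
\E[X^2\wedge1]\ge\frac12\min\Big\{\E X^2,\ \frac{(\E X^2)^2}{2\E X^4}\Big\}.
\]
Since $\E X=0$ and $\sqrt{1+x}\le1+x/2-c(x^2\wedge1)$ for $x\ge-1$, we get $\E\sqrt{1+X}\le1-q$.

For random $\nu$, apply this conditionally on the event $\nu(D)\ge\frac12\nu(M)$, and use Jensen's inequality on its complement. On the complement $\nu(M)\le2\nu(D^c)$, so it contributes at most $\sqrt{2\sigma}$ to $\E\,\nu(M)^{1/2}$.
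\end{proof}

We use the lemma as follows. Start from a probability measure $\mu$, and apply finitely many consecutive steps inside $[0,t]$. Each step consists of an interval without noise followed by an interval with noise, and is of the above form after a dilation. The mean of the measure at time $s$ is $\mu P_s$, and the final mass is a conditional expectation of $\la\mu,Z_{0,t}1\ra$. If the steps have parameters $q_k$ and a common $\sigma$, iteration gives, for small $\ep$,
\begin{equation}\label{iterate}
\E\la\mu,Z_{0,t}1\ra^{1/2}\le e^{-\sum_kq_k}+\sqrt{2\sigma}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}(2d)]
Let $\mu=\delta_x$ and $s_k=3^{-k}$. Use the steps $[s_k,3s_k]$ for $k_0\le k\le N$, where $3s_{k_0}\le t$, with no noise before $s_N$. After dilation by $s_k^{-1/2}$, step $k$ has $T=1$ and $\eta\asymp1/k$. By \eqref{hk}, a number of cells depending only on $\sigma$ carries all but $\sigma$ of the mean mass. Lemma \ref{lem:lower}(1) gives $q_k\ge c_\sigma/k$. In \eqref{iterate}, let $\ep\to0$, then $N\to\infty$, then $\sigma\to0$.
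\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
We first show that for all $t,\sigma>0$ there is $a>0$ such that every admissible family with $a_\ep\equiv a$ satisfies
\begin{equation}\label{strong}
\limsup_{\ep\to0}\ \sup_\mu\ \E\la\mu,Z^\ep_{0,t}1\ra^{1/2}\le2\sqrt\sigma.
\end{equation}
The supremum is over probability measures carried by a ball of radius one.

Choose $R'$ so that the concentric ball of radius $R'$ carries all but $\sigma$ of $\mu P_s$ for every $s\le t$. Dilate by $1/a$. This ball then meets at most $C_{R'}a^{-2}$ cells of the dilated surface, and there is room for $\lfloor t/(a^2(T+1))\rfloor$ steps of length $T+1$. For fixed $T\ge T_0$ and small $a$, Lemma \ref{lem:lower}(2) gives $q_k\ge c_{R'}e^{cT}a^2$. Thus $\sum q_k\ge c_{R'}te^{cT}/T$. Taking $T$ large and then $a$ small, \eqref{strong} follows from \eqref{iterate}.

If $a_\ep\to0$, then for small $\ep$ there is $\lambda_\ep\le1$ with $a(\lambda_\ep v_\ep)=a$. The family $\lambda_\ep V_\ep$ is admissible. By Lemma \ref{lem:basic} and Jensen's inequality, \eqref{strong} holds for $V_\ep$ itself, with every $\sigma$. A finite measure is a sum of finitely many measures carried by cells and a remainder of small mass. The remainder is controlled by the first moment.
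\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\section{Curvature and Global Geometry}

\subsection{Proof of Theorem \ref{thm:geo}(1)}

The second moment is $\la1,e^{tL^\theta}1\ra$. The semigroup preserves positivity, so $\la F,e^{tL^\theta}F\ra\le\sup|F|^2\la1,e^{tL^\theta}1\ra$. Since bounded functions are dense, the growth rate is the top of the spectrum of $L^\theta$. We estimate it with an approximate ground state.

Let $k(r)=K_0(e^{\theta/2}r)$, where $K_0$ is the modified Bessel function, so that $k''+k'/r=e^\theta k$. The expansion of $K_0$ at zero and the relation $a=2e^{-\gamma_E-\theta/2}$ show that $k/\phi^0$ is Lipschitz and positive on $[0,r_0]$. Let $\mathcal J(x,y)$ be the Jacobian of $\exp_x$ at $\exp_x^{-1}y$. It is smooth and symmetric, with
\[
\mathcal J=1-\tfrac16K(x)r^2+O(r^3),\qquad\Delta_yr=1/r+\partial_r\log\mathcal J.
\]
Consequently
\[
\Delta_y(k\mathcal J^{-1/2})=e^\theta k\mathcal J^{-1/2}+k\,\Delta_y\mathcal J^{-1/2}=\big(e^\theta+\tfrac13K+O(r)\big)k\mathcal J^{-1/2},
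\]
and the same holds for $\Delta_x$.

Let $g>0$ be the eigenfunction for $\Lambda_M$, and let $G(x,y)$ be the value of $g$ at the midpoint of $x$ and $y$. The gradient flow of $r$ on $M^2$ fixes the midpoint, so $\nabla r\cdot\nabla G=0$. In normal coordinates one finds $\frac12\Delta G=\frac14\Delta g+O(r)$. Also $\nabla\mathcal J=O(r)$. Hence $\Phi=k\mathcal J^{-1/2}G$ satisfies, for $0<r<r_0$,
\[
\frac{\Delta\Phi}{2\Phi}=e^\theta+\Lambda_M+O(r),
\]
with an error independent of $\theta$. Integrating by parts on $\{r>s\}$ and letting $s\to0$ gives
\begin{equation}\label{gs2}
-\mathcal E(\Phi F)=\int\big(e^\theta+\Lambda_M+O(r)\big)\Phi^2F^2-\frac12\int\Phi^2|\nabla F|^2
\end{equation}
for smooth $F$ supported in $\{r<r_0\}$. Indeed, the boundary term is $O(s\log^2s)$ because $\Phi/\phi^0$ is Lipschitz. By density, \eqref{gs2} holds for all $F\in\mathcal D$ with such support.

Fix $b<r_0$ and take $F=\chi(r/b)$. As $\theta\to\infty$, the proportion of the mass of $\Phi^2$ in $\{r\ge b/2\}$ tends to zero. So the top of the spectrum is at least $e^\theta+\Lambda_M-Cb-o(1)$.

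For the upper bound, take smooth nonnegative functions $\chi_1,\chi_2$ of $r$ with $\chi_1^2+\chi_2^2=1$, $\chi_1=1$ for $r\le b/2$ and $\chi_1=0$ for $r\ge b$. Both gradients vanish where $\chi_2=0$. By compactness, $\frac12(|\nabla\chi_1|^2+|\nabla\chi_2|^2)\le b+C_b\chi_2^2$. For functions supported off the diagonal, $\mathcal E$ is the Dirichlet energy and is nonnegative. The IMS localization formula and \eqref{gs2} therefore give, for every $F$ in the form domain,
\[
-\mathcal E(F)\le(e^\theta+\Lambda_M+Cb)\|\chi_1F\|_{L^2}^2+C_b\|\chi_2F\|_{L^2}^2+b\|F\|_{L^2}^2.
\]
For large $\theta$ this is at most $(e^\theta+\Lambda_M+(C+1)b)\|F\|_{L^2}^2$. Since $b$ is arbitrary, the expansion follows.

Finally, the constant test function and the Gauss--Bonnet theorem give $\Lambda_M\ge2\pi\chi_M/(3m_0)$. Equality means that constants are eigenfunctions, that is, $K$ is constant. \qed

\subsection{Proof of Theorem \ref{thm:geo}(2)}

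For a probability density $f\in C_c(M)$, let $\mathfrak m_\theta(t)=\E\la f,Z^\theta_{0,t}1\ra^{1/2}$. It is the limit of the same quantity for $Z^\ep$. By Lemma \ref{lem:basic} and Jensen's inequality, it is nonincreasing in both $t$ and $\theta$. The flow dies out exactly when $\mathfrak m_\theta(t)\to0$ for every $f$. This gives a threshold $\theta_c\in[-\infty,\infty]$.

\medskip
\emph{Step 1: $\theta_c<\infty$.} Let $\mu$ be a probability measure on a cell, and consider
\[
\sum_z\E\big[(\mu Z^\ep_{0,1})(D_z)^{1/2}\big].
\]
By Jensen's inequality and \eqref{hk}, the cells beyond some fixed distance contribute at most $\frac14$. By \eqref{strong}, for a suitable $a$ and small $\ep$, the remaining cells contribute at most $\frac14$. Both bounds are uniform in $\mu$. The square root is subadditive, so $\sum_z\E[(fZ^\ep_{0,n})(D_z)^{1/2}]$ is at least halved when $n$ increases by one. Hence $\mathfrak m_\theta(n)\le C_f2^{-n}$ for the corresponding $\theta$.

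\medskip
\emph{Step 2: Quadratic volume growth.} Fix $\theta$, $\sigma$ and $o\in M$. By \eqref{hk} and the volume bound, there is $R'$ such that the ball $B\big(o,R'\sqrt{(k+2)\log(k+2)}\big)$ carries all but $\sigma$ of $fP_{2k}$ for every $k\ge0$. This ball meets $O((k+2)\log(k+2))$ cells. Use the steps $[2k,2k+2]$ and Lemma \ref{lem:lower}(1). Then $q_k\ge c/((k+2)\log(k+2))$, which is not summable. By \eqref{iterate}, $\lim_{t\to\infty}\mathfrak m_\theta(t)\le\sqrt{2\sigma}$. So $\theta_c=-\infty$.

\medskip
\emph{Step 3: Uniform transience.} Since $2P_t(x,y)\le P_t(x,x)+P_t(y,y)$, the function
\[
\mathcal G(x,y)=\int_1^\infty P_t(x,y)\,dt
\]
is bounded. On $M^2$ it satisfies $\frac12\Delta\mathcal G=-2P_1$. Take $a_*=1$ and $\Phi=\phi-\frac12+C_1\eta\mathcal G$. By Lemma \ref{lem:two},
\[
L^0\Phi\le C\eta\one_{r\le\ell_0}-2C_1\eta P_1+v\big(C_1\eta\mathcal G-\tfrac12\big).
\]
By \eqref{hk}, we can choose $C_1$ so that the first two terms have a nonpositive sum. If $\theta$ is sufficiently negative, then $\eta$ is so small that $C_1\eta\mathcal G\le\frac12$. In that case $L^0\Phi\le0$ and $\frac12\le\Phi\le\phi$, so $w_t\le2\phi$ for all $t$. Letting $\ep\to0$ at fixed $t$ in \eqref{w}, we find that $\E\la f,Z^\theta_{0,t}1\ra^2$ is bounded uniformly in $t$. The mean equals one, so the flow does not die out, and $\theta_c>-\infty$. \qed

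\end{document}
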